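\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\def\bC{\mathbb C}\def\bN{\mathbb N}\def\bQ{\mathbb Q}
\def\bR{\mathbb R}\def\bZ{\mathbb Z}
\def\cA{\mathcal A}\def\cB{\mathcal B}\def\cC{\mathcal C}
\def\cD{\mathcal D}\def\cE{\mathcal E}\def\cJ{\mathcal J}
\def\cK{\mathcal K}\def\cP{\mathcal P}\def\cS{\mathcal S}
\def\be{\mathbf e}\def\bff{\mathbf f}\def\bg{\mathbf g}
\def\bh{\mathbf h}\def\bp{\mathbf p}\def\bt{\mathbf t}
\def\bu{\mathbf u}\def\bw{\mathbf w}\def\bx{\mathbf x}
\def\by{\mathbf y}\def\bone{\mathbf 1}\def\bzero{\mathbf 0}
\def\bgam{\boldsymbol\gamma}\def\bbet{\boldsymbol\beta}
\def\eps{\varepsilon}\def\lam{\lambda}\def\del{\delta}
\def\le{\leqslant}\def\ge{\geqslant}\def\d{\,\mathrm d}
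\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\rk}{rk}

\title[Missing-digit denominators]
{Diophantine approximation with missing-digit denominators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a Dirichlet theorem, with a power saving, for denominators whose
base $b$ digits are all $0$ or $1$. This confirms a conjecture of Iyer. We also
show that every integer $q\ge 2$ has a multiple of this form with $O_b(\log q)$
digits, and we obtain simultaneous, inhomogeneous and higher-degree analogues.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Two classical results on small fractional parts}

Our starting point is a pair of theorems due to Dirichlet and Heilbronn. Here
$\|\gamma\|$ is the distance from $\gamma\in\bR$ to the nearest integer.

\begin{thm}[Dirichlet's theorem]
If $\gamma\in\bR$ and $N\in\bN$, then
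\[
\min_{1\le x\le N}\|x\gamma\|\le N^{-1}.
\]
\end{thm}

\begin{thm}[Heilbronn's theorem \cite{Hei}]
If $\gamma\in\bR$, $N\in\bN$ and $\eps>0$, then
\[
\min_{1\le x\le N}\|x^2\gamma\|\ll_\eps N^{\eps-1/2}.
\]
\end{thm}

Both estimates save a power of $N$, uniformly in $\gamma$. The second shows that
such a saving can survive when the denominator is confined to a sparse set.

\subsection{Denominators with missing digits}

Fix an integer $b\ge3$, and let $\cD$ be the set of positive integers whose base
$b$ digits all lie in $\{0,1\}$. Applying the pigeonhole principle to the numbers
$1+b+\cdots+b^j$ gives a version of Dirichlet's theorem for $\cD$ with the rate
$1/\log N$. Iyer improved on this using exponential sums.

\begin{thm}[Iyer \cite{Iyer}]
If $\gamma\in\bR$ and $N\ge2$, then
\[
\min_{x\in\cD,\ x\le N}\|x\gamma\|\ll(\log N)^{-2}.
\]
\end{thm}

He predicted that much more is true \cite[Conjecture 7.1]{Iyer}.

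\begin{conj}[Iyer]\label{IyerConj}
There exists $c=c(b)>0$ such that
\[
\min_{x\in\cD,\ x\le N}\|x\gamma\|\ll N^{-c},
\]
uniformly for $\gamma\in\bR$.
\end{conj}

We prove this conjecture in every base.

\begin{thm}[Main theorem]\label{Main}
If $\gamma\in\bR$ and $N\ge1$, then
\[
\min_{x\in\cD,\ x\le N}\|x\gamma\|\ll N^{-1/(100b^2)}.
\]
The implied constant depends only on $b$.
\end{thm}

\begin{rem}
Replacing $\gamma$ by $a\gamma$ gives the same result for the digits $0$ and $a$,
and hence for every digit set that contains $0$ and some other digit. If the
digit $0$ is forbidden, then $\gamma=1/b$ shows that there is no such theorem.
We do not determine the best exponent. Iyer showed that it is at most $1/(b-1)$.
\end{rem}

\subsection{Related work}\label{Related}

With $\gamma=1/q$, Conjecture \ref{IyerConj} implies that every $q\ge2$ has a
multiple in $\cD$ with $O(\log q)$ digits. The distribution of missing-digit
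integers in residue classes was studied by Erd\H os--Mauduit--S\'ark\"ozy
\cite{EMS} and by Konyagin \cite{Kon}, and the same question arises for the
random walk of Chung--Diaconis--Graham \cite{CDG}. The Fourier-analytic method of
these works shows that $O(\log q\log\log q)$ digits suffice when $q$ is large.
For other arithmetic properties of these sets, see \cite{BFLMR,Green}.

The extra factor is inherent in that method. Let $q=b^k-1$ with $k\ge2$, and
reduce a random string of $Ck$ zeros and ones modulo $q$. At each of the
frequencies $1,b,\ldots,b^{k-1}$, its law has a Fourier coefficient of modulus
\[
\prod_{0\le j<k}|\cos(\pi b^j/q)|^C\ge\theta^C,
\]
where $\theta=\theta(b)>0$. The non-trivial coefficients can therefore have
$\ell^1$ norm less than $1$ only if $C\gg\log k$.

A similar logarithm stood in the way of the additive basis conjecture of
Jaeger--Linial--Payan--Tarsi \cite{JLPT}. This asserts that the subset sums of
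any $O_p(1)$ bases of $\mathbb F_p^k$ fill the space. Alon, Linial and Meshulam
\cite{ALM} obtained $O_p(\log k)$, and the conjecture was recently proved by
Keevash and by Zhou; see \cite{Kee}. Those proofs use algebra in characteristic
$p$. In our problem, a block of about $\log_b q$ consecutive powers of $b$ plays
the part of a basis, but the group is cyclic and its exponent is unbounded.

\subsection{Further results}

The rational case is a step in the proof of Theorem \ref{Main}. Here we obtain
the correct order of magnitude for the exponent.

\begin{thm}[Arithmetic progressions]\label{AP}
Let $q\in\bN$. Then $q$ has a multiple $x\in\cD$ with
\[
x<2(b^2q)^{10b}.
\]
If $q$ is coprime to $b$, then every residue class modulo $q$ contains some
$x\in\cD$ satisfying this bound.
\end{thm}

For instance, every $q$ has a multiple whose decimal expansion consists of at
most $100\log_{10}q+202$ zeros and ones. The exponent $10b$ cannot be lowered
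below $b-1$. Indeed, a positive multiple of $q=b^k-1$ has digit sum at least
$(b-1)k$, so if it lies in $\cD$ then it exceeds $q^{b-1}/b$; see
\cite[\S6]{Iyer}.

For a vector $\bgam$, put $\|\bgam\|=\max_l\|\gamma_l\|$.

\begin{thm}[Simultaneous approximation]\label{Sim}
Let $d\in\bN$. There exists $c=c(b,d)>0$ such that
\[
\min_{x\in\cD,\ x\le N}\|x\bgam\|\ll_d N^{-c}
\qquad(\bgam\in\bR^d,\quad N\ge1).
\]
\end{thm}

\begin{thm}[Inhomogeneous approximation]\label{Inh}
Let $\gamma\in\bR$ be neither rational nor Liouville. There exists
$c=c(b,\gamma)>0$ such that
\[
\min_{x\in\cD,\ x\le N}\|x\gamma-\beta\|\ll_\gamma N^{-c}
\qquad(\beta\in\bR,\quad N\ge1).
\]
\end{thm}

The hypothesis on $\gamma$ is needed even for unrestricted denominators.

Iyer also conjectured that $\min\{\|x^2\gamma\|:x\in\cD,\ x\le N\}$ tends to zero
uniformly in $\gamma$ \cite[Conjecture 7.2]{Iyer}. That qualitative statement can
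be deduced from IP polynomial recurrence \cite{BFM}. We obtain a power saving, in
every degree.

\begin{thm}[Higher powers]\label{Pow}
Let $\ell\ge2$ be an integer. There exists $c=c(b,\ell)>0$ such that
\[
\min_{x\in\cD,\ x\le N}\|x^\ell\gamma\|\ll_\ell N^{-c}
\qquad(\gamma\in\bR,\quad N\ge1).
\]
\end{thm}

\subsection{Methods}

The vectors $(x_0,\ldots,x_{n-1})\in\bZ^n$ for which $q\mid\sum_ix_ib^i$ form a
lattice. In a cube of side less than $3$ centred at $(1/2,\ldots,1/2)$, every
integer point has all of its coordinates in $\{0,1\}$. We therefore aim to show
that the lattice translates of such a cube cover $\bR^n$. This calls for a
covering criterion whose constant is small and independent of $n$.

A \emph{box} is a set $\cP=[0,L_1]\times\cdots\times[0,L_n]$ with all $L_j>0$.
For a linear map $\pi:\bR^n\to\bR^r$, define
\[
\nu(\pi,\cP)=\max_{\#J=r}\ |\det(\pi\be_j)_{j\in J}|\prod_{j\in J}L_j,
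\]
where the $\be_j$ are the standard basis vectors. This is the largest volume of
the image of an $r$-dimensional face of $\cP$.

\begin{thm}[Covering by boxes]\label{Cover}
Let $\Lambda\subset\bQ^n$ be a lattice of rank $n$, and let $\cP_1,\ldots,\cP_s$
be boxes. Suppose
\begin{equation}\label{FaceCondition}
\sum_{a\le s}\nu(\pi,\cP_a)^{1/r}\ge e
\end{equation}
for every $r\ge1$ and every linear map $\pi:\bR^n\to\bR^r$ with
$\pi(\Lambda)=\bZ^r$. Then
\[
\cP_1+\cdots+\cP_s+\Lambda=\bR^n.
\]
\end{thm}

We apply this with one box for each of $10b$ blocks of digits. In each digit
direction, the sum of these boxes has side at most $1.1e=2.990\ldots$, which is
just small enough.

To prove Theorem \ref{Cover}, we minimise a function of the orders of vanishing
of Laurent polynomials. This variational method appears in the OpenAI preprint on
Fujita's freeness conjecture \cite{OAI}, and Wang and Xue \cite{WX} adapted it to
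prove the flatness and subspace flatness conjectures. Our function has the same
shape as that of \cite[(3.4)]{WX}. Wang and Xue cut down the centre of the
minimiser in up to $n$ steps, which costs a factor of order $\log n$. Such a loss
is unavoidable for general convex bodies, but we cannot afford it.

We proceed in one step. The minimising filtration is unique, so it is invariant
under translation by any point of its centre. The passage from uniqueness to
invariance goes back to Kempf \cite{Kem}, and the use of common bases and the
summation formula to prove uniqueness is familiar from K-stability; see
Xu--Zhuang \cite{XZ}. We then use the shape of a box to show that the stabiliser
is finite. This makes the centre a point, and H\"ormander's theorem supplies the
lattice points.

\subsection*{Organisation}

Section \ref{Prep} collects the tools that we need. We study the minimiser in
\S\ref{Extremal}, and prove Theorem \ref{Cover} in \S\ref{Boxes}. The Diophantine
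results are deduced in \S\ref{Final}.

\subsection*{Notation}

We use the Vinogradov and Landau symbols in the usual way. In the Diophantine
statements, implied constants may depend on $b$ and on any subscripts. The letter
$e$ always denotes the base of the natural logarithm, and $|\cdot|_\infty$ is the
supremum norm.

\section{Preparation}\label{Prep}

\subsection{Integrability thresholds}

Let $\Lambda$ be a free abelian group of rank $n$. Let
$T=\mathrm{Hom}(\Lambda,\bC^\times)$, with identity $\bone$, and let
$R=\bC[\Lambda]$. A basis of $\Lambda$ identifies $T$ with $(\bC^\times)^n$, and
$R$ with the ring of Laurent polynomials in $z_1,\ldots,z_n$. For finite
$\cS\subset\Lambda$, let $V(\cS)$ be the span of the monomials $z^\lam$ with
$\lam\in\cS$. This space is preserved by the translations $f(z)\mapsto f(\zeta z)$,
where $\zeta\in T$.

Let $\bff=(f_1,\ldots,f_N)$ be a tuple of non-zero elements of $R$. For
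$\zeta\in T$ and $\bt\in[0,\infty)^N$, put
\begin{align*}
P_\zeta(\bff)&=\Bigl\{\bp\in[0,\infty)^N:
\prod_i|f_i|^{-2p_i}\text{ is integrable near }\zeta\Bigr\},\\
\Theta_\zeta(\bff,\bt)&=\sup\{\bp\cdot\bt:\bp\in P_\zeta(\bff)\}.
\end{align*}
We omit the subscript when $\zeta=\bone$. The set $P_\zeta(\bff)$ is convex, by
H\"older's inequality. It contains all sufficiently small $\bp$, and is closed
under decreasing coordinates. The function $\Theta_\zeta(\bff,\cdot)$ is
subadditive and positively homogeneous. Its value at $\bt$ is finite if and only
if $f_i(\zeta)=0$ whenever $t_i>0$.

Besides resolution of singularities and the basic theory of log canonical
thresholds \cite[\S9.3]{Laz}, we require three results from complex geometry.

\begin{thm}[Semicontinuity; Demailly--Koll\'ar \cite{DK}]\label{Semi}
Let $V$ be a finite-dimensional subspace of $R$. Then
\[
f\mapsto\sup\{c\ge0:|f|^{-2c}\text{ is integrable near }\bone\}
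\]
is positive and lower semicontinuous on $V\setminus\{0\}$.
\end{thm}

\begin{thm}[Summation; Takagi \cite{Tak}, Jow--Miller \cite{JM}]\label{Sum}
Let $g_1,\ldots,g_N\in R$ be non-zero, and let $c>0$. If
$(\sum_i|g_i|^2)^{-c}$ is integrable near $\bone$, then so is
$\prod_i|g_i|^{-2c_i}$ for some $c_1,\ldots,c_N\ge0$ with sum $c$.
\end{thm}

This follows from the formula for multiplier ideals
\[
\cJ\bigl((g_1,\ldots,g_N)^c\bigr)
=\sum_{c_1+\cdots+c_N=c}\cJ(g_1^{c_1}\cdots g_N^{c_N}),
\]
which refines an inclusion due to Musta\c t\u a \cite{Mus}. In a local ring, a
sum of ideals is the unit ideal only if one of the summands is.

\begin{thm}[H\"ormander's estimate; see {\cite[Chapter VIII, \S6]{Dem}}]\label{Hor}
Let $\varphi$ be plurisubharmonic on a pseudoconvex open set
$\Omega\subseteq\bC^n$, and let $0<\del\le1$. Let $g$ be a smooth, compactly
supported, $\bar\partial$-closed $(0,1)$-form on $\Omega$ with
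$\int_\Omega|g|^2e^{-\varphi}<\infty$. Then there exists $u$ such that
\[
\bar\partial u=g,\qquad
\int_\Omega|u|^2e^{-\varphi}(1+|z|^2)^{-\del}<\infty.
\]
\end{thm}

\subsection{Monomial valuations}

A \emph{chart} is a holomorphic map $\Phi$ from a polydisc about $\bzero\in\bC^n$
to $T$, such that $\Phi(\bzero)=\bone$, which is injective off the coordinate
hyperplanes and whose Jacobian is $u_1^{\kappa_1}\cdots u_n^{\kappa_n}$ times a
nowhere-zero function. Give the coordinate $u_j$ a weight $\alpha_j\ge0$. For
$f\in R$, let $v(f)$ be the least weight of a monomial in the Taylor series of
$f\circ\Phi$, with $v(0)=\infty$. Then
\[
v(fg)=v(f)+v(g),\qquad v(f+g)\ge\min\{v(f),v(g)\},\qquad v(z^\lam)=0.
\]
We call $v$, together with its chart and weights, a \emph{monomial valuation}.
Its \emph{log discrepancy} is
\[
A(v)=\sum_j\alpha_j(\kappa_j+1),
\]
and its \emph{centre} is the image under $\Phi$ of
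$\{\bu:u_j=0\text{ whenever }\alpha_j>0\}$. The centre is connected and contains
$\bone$. We have $v(f)>0$ if and only if $f$ vanishes on the centre.

\begin{lem}\label{Test}
Let $\zeta$ lie in the centre of a monomial valuation $v$. Let $f_i,g_j\in R$ be
non-zero, and let $p_i,\del\ge0$. If
$\prod_i|f_i|^{-2p_i}(\sum_j|g_j|^2)^{-\del}$ is integrable near $\zeta$, then
\[
\sum_ip_iv(f_i)+\del\min_jv(g_j)\le A(v).
\]
In particular, if $v(f_i)\ge t_i$ for all $i$, then
$\Theta_\zeta(\bff,\bt)\le A(v)$.
\end{lem}

\begin{proof}
Write $\zeta=\Phi(\bu^0)$, where $u^0_j=0$ whenever $\alpha_j>0$, and fix a small
$\eta>0$. For $0<\rho\le1$, consider the region
\[
\eta\rho^{\alpha_j}<|u_j|<2\eta\rho^{\alpha_j}\quad(\alpha_j>0),
\qquad|u_j-u_j^0|<\eta\quad(\alpha_j=0).
\]
Its image lies close to $\zeta$ and has volume $\gg\rho^{2A(v)}$. On this image
we have $f\ll_f\rho^{v(f)}$ for each non-zero $f\in R$. Integrate over the image
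and let $\rho\to0$.
\end{proof}

The converse combines Theorem \ref{Sum} with the standard retraction of a
valuation onto a log resolution \cite{JoM}.

\begin{lem}\label{Realise}
If $\Theta(\bff,\bt)<\infty$, then there is a monomial valuation $v$ such that
$v(f_i)\ge t_i$ for all $i$ and $A(v)=\Theta(\bff,\bt)$.
\end{lem}

\begin{proof}
By Lemma \ref{Test}, it is enough to obtain $A(v)\le\Theta(\bff,\bt)$. Discard
the $f_i$ with $t_i=0$. If none remain, take all weights to be zero. Otherwise,
every $f_i$ vanishes at $\bone$.

Let $Y\to T$ be a log resolution of $\prod_if_i$. Each point of $Y$ above $\bone$
provides a chart in which the $f_i$ are monomials times units. Only finitely many
systems of exponents occur, for the $f_i$ and for the Jacobian. The vectors
$(A(v),v(f_1),\ldots,v(f_N))$ arising from these charts thus form a finite union
of finitely generated cones, on which the first coordinate bounds the others up
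to a constant. By compactness, it suffices to find such a $v$ with
\[
v(f_i)\ge t_i'\quad(1\le i\le N),\qquad A(v)\le\Theta(\bff,\bt),
\]
for any given rationals $t'_i\in(0,t_i]$.

Choose $D\in\bN$ such that each $D/t_i'$ is an integer, and put
$g_i=f_i^{D/t'_i}$. Let $c$ be the log canonical threshold of the ideal
$(g_1,\ldots,g_N)$ at $\bone$. For each $c'\in(0,c)$, Theorem \ref{Sum} gives
$\bp\in P(\bff)$ with $\bp\cdot\bt'=Dc'$. Hence $Dc\le\Theta(\bff,\bt)$.

The threshold is computed by a prime divisor $E$ on a smooth model over $Y$. That
is, the image of $E$ in $T$ contains $\bone$, and the log discrepancy of $E$ is
$c\min_i\ord_E(g_i)$. Use the chart at a point above $\bone$ in the image of $E$
in $Y$. Put
\[
\alpha_j=\frac{D\ord_E(u_j)}{\min_i\ord_E(g_i)}
\]
if $u_j=0$ is a component of the normal crossings divisor, and $\alpha_j=0$
otherwise. Then $v(g_i)\ge D$, so $v(f_i)\ge t'_i$. A reduced simple normal
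crossings divisor is log canonical, so the log discrepancy of $E$ is at least
$\sum_j(\kappa_j+1)\ord_E(u_j)$, the sum being over these components. Therefore
$A(v)\le Dc$.
\end{proof}

\subsection{Filtrations}

A \emph{filtration} of a finite-dimensional space $V$ is a function
$\omega:V\setminus\{0\}\to[0,\infty)$ such that, for some basis $(f_i)$,
\[
\omega\Bigl(\sum_ic_if_i\Bigr)=\min\{\omega(f_i):c_i\ne0\}.
\]
Such a basis is \emph{adapted}. Setting $\omega(0)=\infty$, the sets
$V_{\ge t}=\{\omega\ge t\}$ and $V_{>t}=\{\omega>t\}$ are subspaces. Any two
filtrations have a common adapted basis, since this is true of any two flags.
Define
\begin{equation}\label{Zdef}
Z(\omega)=\sum_ie^{-\omega(f_i)}=\int_0^\infty e^{-t}\dim(V/V_{>t})\d t.
\end{equation}
Increasing $\omega$ cannot increase $Z(\omega)$. A monomial valuation $v$
restricts to a filtration of $V(\cS)$, and we denote the corresponding quantity
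by $Z_v(\cS)$.

\begin{lem}\label{Zprops}
Let $v$ be a monomial valuation.
\begin{enumerate}[(a)]
\item The set function $Z_v$ is monotone, submodular, subadditive and invariant
under translation by $\Lambda$.
\item If subsets $\cS_h$ of a finite set $\cB$ cover each element at least $M$
times, then $\sum_hZ_v(\cS_h)\ge MZ_v(\cB)$.
\item Let $\lam\in\Lambda$, and put $\cS_k=\cS+\{0,\lam,\ldots,(k-1)\lam\}$. Then
$Z_v(\cS_k)/k$ is non-increasing in $k$.
\end{enumerate}
\end{lem}

\begin{proof}
By \eqref{Zdef}, we have $Z_v(\cS)=\int_0^\infty e^{-t}\rk_t(\cS)\d t$, where
$\rk_t(\cS)$ is the rank of $\{z^\lam:\lam\in\cS\}$ modulo the ideal $\{v>t\}$.
It suffices to prove (a) and (b) for $\rk_t$. Part (a) is clear, as monomials are
units. For (b), take a maximal independent subset $I$ of $\cB$, and sum the
inequalities $\rk_t(\cS_h)\ge\#(\cS_h\cap I)$.

Applying (a) to $\cS_k$ and $\cS_k+\lam$ gives
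$Z_v(\cS_{k+1})+Z_v(\cS_{k-1})\le2Z_v(\cS_k)$, where $\cS_0=\emptyset$. This
implies (c).
\end{proof}

\section{The extremal filtration}\label{Extremal}

Throughout this section, we fix $c>0$ and finite sets
$\cA_1,\ldots,\cA_s\subset\Lambda$, each containing $0$. Put $V_a=V(\cA_a)$.

\subsection{Existence and uniqueness}

Let $\omega=(\omega_1,\ldots,\omega_s)$, where $\omega_a$ is a filtration of
$V_a$. Choose adapted bases, concatenate them to form $\bff=(f_{a,i})$, and put
$t_{a,i}=\omega_a(f_{a,i})$. Define
\[
\Theta_\zeta(\omega)=\Theta_\zeta(\bff,\bt).
\]
This does not depend on the bases. To see this, we may translate so that
$\zeta=\bone$, and suppose that $\Theta(\bff,\bt)<\infty$. The valuation $v$ of
Lemma \ref{Realise} satisfies $v\ge\omega_a$ on $V_a$. By Lemma \ref{Test}, any
other adapted bases give a value at most $A(v)=\Theta(\bff,\bt)$, and equality
follows by symmetry.

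We seek to minimise
\[
\Psi(\omega)=\Theta(\omega)+c\sum_{a\le s}\log Z(\omega_a).
\]
The torus $T$ acts on tuples of filtrations by translation.

\begin{lem}\label{Unique}
The function $\Psi$ has a unique minimiser $\omega$. Its stabiliser $H$ is an
algebraic subgroup of $T$, and contains every $\zeta$ for which
$\Theta_\zeta(\omega)\le\Theta(\omega)$.
\end{lem}

\begin{proof}
The value of $\Psi$ at the zero filtrations is finite. If
$\Theta(\omega)<\infty$, then every basis element of positive weight vanishes at
$\bone$. As $1\in V_a$, it follows that
\begin{equation}\label{MinZero}
\min_it_{a,i}=0\qquad(1\le a\le s),
\end{equation}
and so $\Psi(\omega)\ge\Theta(\omega)$.

Fix inner products on the $V_a$. Every filtration has an orthonormal adapted
basis, and the orthonormal bases form a compact set. For such bases, Theorem
\ref{Semi} gives $\Theta(\bff,\bt)\gg|\bt|_\infty$ uniformly, so we may confine
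$\bt$ to a compact set too. If $\bp\in P(\bff)$ is rational and $0<\eta<1$, then
Theorem \ref{Semi}, applied to a product of powers of the $f_{a,i}$, shows that
$(1-\eta)\bp\in P(\bff')$ for all $\bff'$ close to $\bff$. Thus $\Psi$ is lower
semicontinuous in $(\bff,\bt)$, and it attains its minimum.

Given two minimisers, choose common adapted bases, with weights $\bt$ and $\bt'$.
The function $\Theta(\bff,\cdot)$ is convex. The function
$\log\sum_ie^{-t_{a,i}}$ is convex along the segment from $\bt$ to $\bt'$, and
strictly so unless $t_{a,i}-t'_{a,i}$ is independent of $i$. These differences
are therefore independent of $i$ for each $a$, and \eqref{MinZero} gives
$\bt=\bt'$.

The group $H$ is the stabiliser of finitely many subspaces, so it is algebraic.
Translating by $\zeta$ preserves each $Z(\omega_a)$ and replaces $\Theta(\omega)$
by $\Theta_\zeta(\omega)$. The final assertion now follows from uniqueness.
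\end{proof}

For the rest of this section, $\omega$ and $H$ are as in Lemma \ref{Unique}.

\subsection{Finite stabiliser}

\begin{lem}\label{Finite}
Identify $\Lambda$ with $\bZ^n$, and let $\cK=c\sum_a\mathrm{conv}(\cA_a)$. If
$H$ is finite, then $\cK+\Lambda=\bR^n$.
\end{lem}

\begin{proof}
Take adapted bases $\bff$ with weights $\bt$, and let $v$ be given by Lemma
\ref{Realise}. By Lemmas \ref{Test} and \ref{Unique}, the centre of $v$ lies in
$H$. Being connected, it equals $\{\bone\}$. Hence
\[
v_*:=\min_jv(z_j-1)>0.
\]

Put $p_{a,i}=ce^{-t_{a,i}}/Z(\omega_a)$, so that $\sum_ip_{a,i}=c$. Let $\bu$
have non-negative coordinates. Replacing $\bt$ by $\bt+\eps\bu$ changes $\Psi$ by
at most
\[
\eps\Theta(\bff,\bu)-\eps\,\bp\cdot\bu+O(\eps^2).
\]
By minimality, we have $\bp\cdot\bu\le\Theta(\bff,\bu)$. As $P(\bff)$ is convex
and closed under decreasing coordinates, the separating hyperplane theorem places
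$\bp$ in its closure. Consequently,
\begin{equation}\label{klt}
(1-\eta)\bp\in P(\bff)\qquad(0<\eta<1).
\end{equation}
Replacing $\bt$ by $(1-\eps)\bt$ similarly gives
$\bp\cdot\bt\ge\Theta(\bff,\bt)$, whence
\begin{equation}\label{lcplace}
\sum_{a,i}p_{a,i}v(f_{a,i})\ge A(v).
\end{equation}

Let $\bw\in\bR^n$ and $0<\del\le1$, and choose $\eta\in(0,1)$ with
$\eta A(v)<\del v_*$. The function
\[
\varphi=(1-\eta)\sum_{a,i}p_{a,i}\log|f_{a,i}|^2
+\del\log\sum_j|z_j-1|^2+\sum_j(w_j+1)\log|z_j|^2
\]
is plurisubharmonic on the pseudoconvex set $T=(\bC^\times)^n$. By \eqref{klt},
the function $e^{-\varphi}$ is locally integrable on $U\setminus\{\bone\}$, for
some neighbourhood $U$ of $\bone$. By \eqref{lcplace} and Lemma \ref{Test}, it is
not integrable near $\bone$.

Let $\chi$ be smooth, compactly supported in $U$, and equal to $1$ near $\bone$.
Apply Theorem \ref{Hor} with $g=\bar\partial\chi$, and put $F=\chi-u$. Then $F$
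is holomorphic on $T$. Near $\bone$, the function $u$ is holomorphic and
$|u|^2e^{-\varphi}$ is integrable, so $u(\bone)=0$. Thus $F(\bone)=1$, and some
monomial $z^\lam$ has non-zero coefficient in the Laurent series of $F$.

Write $y_j=\log|z_j|$, and let $\sigma$ be the support function of
$\bw+\cK+[0,2\del]^n$. Since $f_{a,i}\in V(\cA_a)$ and $0\in\cA_a$, we have
\[
\varphi+\del\log(1+|z|^2)\le2\sigma(\by)+2\sum_jy_j+O(1).
\]
Now $\chi$ has compact support, so polar coordinates and Parseval's identity give
\[
\int_{\bR^n}e^{2\lam\cdot\by-2\sigma(\by)}\d\by<\infty.
\]
This forces $\lam\in\bw+\cK+[0,2\del]^n$, for otherwise the exponent would be
positive on an open cone. Letting $\del\to0$, we conclude that $\Lambda$ meets
$\bw+\cK$. As $\bw$ was arbitrary, the lemma follows.
\end{proof}

\subsection{Infinite stabiliser}

Now suppose that $r=\dim H\ge1$. The identity component $H^0$ is a subtorus. Let
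$\pi:\Lambda\to\bZ^r$ be the surjection given by restricting characters to $H^0$,
and put $\Lambda'=\ker\pi$. The \emph{fibres} of a set $\cS\subset\Lambda$ are
the sets $\cS\cap\pi^{-1}(\bh)$, for $\bh\in\bZ^r$.

\begin{lem}\label{Infinite}
There is a monomial valuation $v$ with the following properties.
\begin{enumerate}[(a)]
\item For every finite $\cS\subset\Lambda$, we have
$Z_v(\cS)=\sum_\bh Z_v(\cS\cap\pi^{-1}(\bh))$.
\item For each $a$, let $\cA'_a\subseteq\cA_a$, let $\cB_a\subseteq\Lambda'$ be
finite and non-empty, and let $M_a>0$. Suppose that
\begin{equation}\label{Common}
\begin{gathered}
\text{each fibre of }\cA'_a\text{ lies in a translate of }\cB_a,\\
Z_v(\cA'_a)\ge M_a^rZ_v(\cB_a).
\end{gathered}
\end{equation}
Then
\begin{equation}\label{Obstruction}
c\sum_{a\le s}\frac{Z_v(\cA_a')}{Z_v(\cA_a)}\Bigl(\frac{M_a}e-1\Bigr)\le1.
\end{equation}
\end{enumerate}
\end{lem}

\begin{proof}
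Split $\Lambda=\Lambda'\oplus\bZ^r$. Then $T=T'\times H^0$ and
$R=R'[w_1^{\pm1},\ldots,w_r^{\pm1}]$, where $R'=\bC[\Lambda']$. As $\omega$ is
$H^0$-invariant, it has adapted bases consisting of $H^0$-eigenvectors. These
have the form $f_{a,i}=f'_{a,i}w^{\bh(a,i)}$ with $f'_{a,i}\in R'$. Monomials are
units, so
\[
\Theta_{(\zeta',\bone)}(\omega)=\Theta_{\zeta'}(\bff',\bt)\qquad(\zeta'\in T').
\]
Apply Lemma \ref{Realise} on $T'$ to $(\bff',\bt)$, obtaining a valuation $v'$.
If $T'$ is a point, then $v'$ is the trivial valuation of $\bC$. By Lemmas
\ref{Test} and \ref{Unique}, the centre of $v'$ lies in $H$. By connectedness it
lies in $T'\cap H^0=\{\bone\}$. Therefore
\begin{equation}\label{Trivial}
v'(z^\lam-1)>0\qquad(\lam\in\Lambda').
\end{equation}

For $\eps\ge0$, extend $v'$ to a monomial valuation $v_\eps$ of $R$ by giving
weight $\eps$ to each of $w_1-1,\ldots,w_r-1$. Then
\[
A(v_\eps)=\Theta(\omega)+r\eps.
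\]
We take $v=v_0$. The Laurent coefficients of an element of $R$, and its Taylor
coefficients at $w=\bone$, span the same subspace of $R'$. Hence
\[
v\Bigl(\sum_\bh g_\bh w^\bh\Bigr)=\min_\bh v'(g_\bh),
\]
which proves (a). Moreover, we have $v\ge\omega_a$ on $V_a$, so
$Z_v(\cA_a)\le Z(\omega_a)$.

We come to (b). Fix $a$ for the moment. For a subspace $W$ of $R$, write
$\gr_tW=W_{\ge t}/W_{>t}$, with respect to $v$. By \eqref{Trivial},
multiplication by a monomial of $R'$ acts trivially on $\gr_tR'$. The first
condition in \eqref{Common} therefore gives
\[
\gr_tV(\cA_a')\subseteq\gr_tV(\cB_a)\otimes\bC[w_1^{\pm1},\ldots,w_r^{\pm1}].
\]
For each $t$, choose a basis of the left hand side adapted to the order of
vanishing at $w=\bone$. The leading forms of the basis elements of order $k$ are
linearly independent, so the number of such elements is at most
\begin{equation}\label{Jets}
\binom{k+r-1}{r-1}\dim\gr_tV(\cB_a).
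\end{equation}
Extend to a basis of $\gr_tV_a$, and lift to $V_a$. Doing this for all $t$
produces a basis $(g_i)$ of $V_a$ adapted to $v$. Let $I$ index the elements that
come from the spaces $\gr_tV(\cA'_a)$. Let $k_i$ be the order of vanishing for
$i\in I$, and put $k_i=0$ otherwise.

All Taylor coefficients of $g_i$ at $w=\bone$ have valuation at least $v(g_i)$.
Those of degree less than $k_i$ have strictly greater valuation, and there are
finitely many of them. Thus, for small $\eps>0$,
\begin{equation}\label{Gain}
v_\eps(g_i)\ge v(g_i)+\eps k_i.
\end{equation}

Put $\beta=e/M_a$. Using \eqref{Jets}, then \eqref{Common} and the inequality
$1-e^{-\beta}\ge\beta e^{-\beta}$, we find that
\[
\sum_{i\in I}e^{-v(g_i)-\beta k_i}\le\frac{Z_v(\cB_a)}{(1-e^{-\beta})^r}
\le e^{-r(1-\beta)}Z_v(\cA'_a).
\]
As $\sum_{i\in I}e^{-v(g_i)}=Z_v(\cA_a')$, Jensen's inequality yields
\begin{equation}\label{MeanOrder}
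\bar k_a:=\frac1{Z_v(\cA_a)}\sum_ik_ie^{-v(g_i)}
\ge r\,\frac{Z_v(\cA'_a)}{Z_v(\cA_a)}\Bigl(\frac{M_a}e-1\Bigr).
\end{equation}

Finally, let $\omega^\eps$ be the tuple of filtrations induced by $v_\eps$. Lemma
\ref{Test} gives $\Theta(\omega^\eps)\le\Theta(\omega)+r\eps$, and \eqref{Gain}
gives
\[
\log Z(\omega_a^\eps)\le\log Z_v(\cA_a)-\eps\bar k_a+O(\eps^2).
\]
Hence
\[
\Psi(\omega^\eps)\le\Psi(\omega)+\eps\Bigl(r-c\sum_a\bar k_a\Bigr)+O(\eps^2).
\]
By minimality we have $c\sum_a\bar k_a\le r$, and \eqref{Obstruction} follows
from \eqref{MeanOrder}.
\end{proof}

\section{Covering by boxes}\label{Boxes}

We now prove Theorem \ref{Cover}. In this section, implied constants may depend
on $\Lambda$ and on the boxes.

The conclusion is preserved under limits of the side lengths. Enlarging every
side slightly, we may therefore assume that the side lengths $L_{a,j}$ of the
$\cP_a$ are rational, and that \eqref{FaceCondition} is always strict. Choose
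$D\in\bN$ such that $D\bZ^n\subseteq\Lambda$, and let $m$ run through the
positive integers for which every $mL_{a,j}$ is a multiple of $D$. We apply
\S\ref{Extremal} with
\[
c=1/m,\qquad\cA_a=\Lambda\cap\prod_{j\le n}[0,mL_{a,j}).
\]

If the stabiliser is finite for some $m$, then Lemma \ref{Finite} completes the
proof. Otherwise, Lemma \ref{Infinite} supplies $r$, $\pi$ and $v$ for each $m$.
We extend $\pi$ linearly to $\bR^n$. Passing to a subsequence, we may assume that
$r$ is constant, and that the kernels $\Lambda'$ are either all equal or pairwise
distinct. In each case we will contradict \eqref{Obstruction} as $m\to\infty$.
The constructions treat one box at a time, so we drop the index $a$ while
describing them.

\subsection{The case of equal kernels}

After changing basis in $\bZ^r$, we may assume that $\pi$ is independent of $m$.
Let $J$ attain the maximum in the definition of $\nu(\pi,\cP)$. For
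$\bh\in\bZ^r$, let $\bu_\bh\in\bR^n$ be the unique vector supported on $J$ with
$\pi\bu_\bh=\bh$. As $\Lambda'$ is a lattice of full rank in the real kernel of
$\pi$, there exist a constant $C$ and vectors $\mu_\bh\in\Lambda$ such that
\[
\pi\mu_\bh=\bh,\qquad|\mu_\bh-\bu_\bh|_\infty\le C.
\]
Define
\begin{align*}
\cB&=\{\lam\in\Lambda':C\le\lam_j<mL_j-C\quad(j\notin J)\},\\
\cS_\bh&=\{\lam\in\cB:\lam+\mu_\bh\in\cA\},
\qquad\cA'=\bigcup_\bh(\cS_\bh+\mu_\bh).
\end{align*}
An element of $\Lambda'$ is determined by its coordinates outside $J$, so $\cB$
is finite. Each fibre of $\cA'$ lies in a translate of $\cB$.

A point $\lam\in\cB$ belongs to $\cS_\bh$ whenever
\[
C\le(\lam+\bu_\bh)_j<mL_j-C\qquad(j\in J).
\]
These $\bh$ include the integer points in a translate of the $(m-O(1))$-fold
dilate of a fixed parallelepiped of volume $\nu(\pi,\cP)$. There are thus at
least $(1-o(1))m^r\nu(\pi,\cP)$ of them, uniformly in $\lam$. By Lemmas
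\ref{Infinite}(a) and \ref{Zprops}(b), we have \eqref{Common} with
\[
M=(1-o(1))\,m\,\nu(\pi,\cP)^{1/r}.
\]

Let $C'\ge2C$ be a fixed multiple of $D$. Any $\lam$ in the set
\[
\cA''=\Lambda\cap\prod_{j\le n}[C',mL_j-C')
\]
satisfies $\lam-\mu_{\pi\lam}\in\cB$. Hence $\cA''\subseteq\cA'$, and in
particular $\cB$ is non-empty for large $m$. Applying Lemma \ref{Zprops}(c) to
slabs of width $D$, in each coordinate direction in turn, gives
\[
Z_v(\cA')\ge Z_v(\cA'')\ge Z_v(\cA)\prod_{j\le n}\Bigl(1-\frac{2C'}{mL_j}\Bigr)
=(1-o(1))Z_v(\cA).
\]
The left hand side of \eqref{Obstruction} therefore tends to
\[
e^{-1}\sum_a\nu(\pi,\cP_a)^{1/r}>1,
\]
which is a contradiction.

\subsection{The case of distinct kernels}

Fix a basis $\lam^{(1)},\ldots,\lam^{(n)}$ of $\Lambda$, and let $\Delta$ be the
largest absolute value of an $r\times r$ minor of $(\pi\lam^{(i)})_i$. These
minors are integers and determine $\Lambda'$, so $\Delta\to\infty$ as
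$m\to\infty$. Put
\[
\cE_k=\Bigl\{\sum_ic_i\lam^{(i)}:c_1,\ldots,c_n\in\{0,1,\ldots,k-1\}\Bigr\}.
\]
Choose $k\asymp m$ such that $\cA$ contains a translate of $\cE_{2k}$. We take
\[
\cA'=\cA,\qquad\cB=(\cA-\cA)\cap\Lambda',
\]
so that each fibre of $\cA'$ lies in a translate of $\cB$.

Let $\cB_0$ be a fibre of $\cE_k$ for which $Z_v$ is largest. The set $\cA-\cA$
is covered by $O(1)$ translates of $\cE_k$, and each of these meets $\Lambda'$ in
a translate of a fibre of $\cE_k$. Thus $Z_v(\cB)\ll Z_v(\cB_0)$. On the other
hand, we have $\cB_0+\cE_k\subseteq\cE_{2k}$, so at least $\#\pi(\cE_k)$ fibres
of $\cA$ contain a translate of $\cB_0$. By Lemma \ref{Infinite}(a),
\[
Z_v(\cA)\gg\#\pi(\cE_k)\,Z_v(\cB).
\]

We estimate $\#\pi(\cE_k)$ by counting cosets, as in
\cite[Proposition 2.2]{WX}. Some $r$ of the vectors $\pi\lam^{(i)}$ generate a
subgroup of index $\Delta$ in $\bZ^r$, and the remaining ones generate the
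quotient. The set of cosets represented by sums of at most $j$ of the remaining
vectors, with repetition allowed, grows strictly with $j$ until it is the whole
quotient. Taking $j=k-1$ gives
\[
\#\pi(\cE_k)\ge k^r\min\{k,\Delta\}.
\]
We thus have \eqref{Common} with $M/m\to\infty$. The left hand side of
\eqref{Obstruction} tends to infinity, and this contradiction establishes Theorem
\ref{Cover}.

\section{Completing the proofs}\label{Final}

\subsection{Blocks of digits}

All five Diophantine results rest on the following consequence of Theorem
\ref{Cover}. When $d=0$, the vectors $\bgam,\bbet,\bh$ are absent.

\begin{lem}\label{Blocks}
Let $d\ge0$ and $\bgam\in\bR^d$, and let $n,q,Q\in\bN$ with $q$ coprime to $b$.
Suppose $\{0,1,\ldots,n-1\}$ contains $10b$ pairwise disjoint blocks
$\{j,j+1,\ldots,j+k\}$, possibly of different lengths, each of which satisfies
\begin{equation}\label{Good}
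\Bigl|\frac aq-b^j\,\bh\cdot\bgam\Bigr|>\frac{d+1}{b^k}
\qquad\bigl(\bzero\ne(a,\bh)\in\bZ^{1+d},\quad|\bh|_\infty\le(d+1)Q\bigr).
\end{equation}
Then, for any $\bbet\in\bR^d$, every residue class modulo $q$ contains some
$x\in\cD$ such that
\[
x<2b^n,\qquad\|x\bgam-\bbet\|\le2/Q.
\]
\end{lem}

\begin{proof}
The hypothesis is an open condition on $\bgam$, and the conclusion is a closed
one, so we may assume that $\bgam\in\bQ^d$. For
$\bx=(x_0,\ldots,x_{n-1})\in\bZ^n$, write $[\bx]=\sum_ix_ib^i$. Consider the
lattice
\[
\Lambda=\{(\bx,\by)\in\bZ^n\times\bQ^d:\ q\mid[\bx],\quad
\by-[\bx]\bgam\in\bZ^d\}.
\]
Denote the standard basis by $\be_0,\ldots,\be_{n-1},\be'_1,\ldots,\be'_d$, and
put $\bg_i=\be_i+b^i\sum_l\gamma_l\be'_l$. The vectors
\[
\be'_l,\qquad\be_{i+1}-b\be_i,\qquad q\bg_i
\]
lie in $\Lambda$. As $b$ is invertible modulo $q$, we also have
\begin{equation}\label{Generate}
\bg_i\in\bZ\bg_j+\Lambda\qquad(0\le i,j<n).
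\end{equation}

To a block $\{j,\ldots,j+k\}$ we attach the box $\cP$ that has side $b+1$ in the
directions $\be_j,\ldots,\be_{j+k}$, side $1$ in the other directions $\be_i$,
and side $1/Q$ in the directions $\be'_l$. We claim that
\begin{equation}\label{Minor}
\nu(\pi,\cP)\ge1
\end{equation}
whenever $\pi(\Lambda)=\bZ^r$.

Let $U$ be the span of the integer vectors $\pi(\be_{i+1}-b\be_i)$ for
$j\le i<j+k$. Let $W$ be the span of $U$, $\pi\be_j$ and the $\pi\be'_l$. These
subspaces are rational, so $\bZ^r$ induces a lattice in each of
\[
U,\qquad W/U,\qquad\bR^r/W.
\]
In each of these spaces, we select a basis whose determinant has absolute value
at least $1$ with respect to the induced lattice.

For $U$, we take any basis from among its defining vectors. For $\bR^r/W$, we
take any basis from among the images of the $\pi\be_i$. These are lattice
vectors, by \eqref{Generate}.

The space $W/U$ has dimension $\rho\le d+1$, and we may suppose that $\rho\ge1$.
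As $\pi\be_{j+k}\equiv b^k\pi\be_j$ modulo $U$, it is spanned by the images of
\[
\bw_0=\pi\be_{j+k},\qquad\bw_l=Q^{-1}\pi\be'_l\quad(1\le l\le d).
\]
Let $\xi$ be a non-zero element of the dual lattice of $W/U$. Then
$a=\xi(q\pi\bg_j)$ and $h_l=\xi(\pi\be'_l)$ are integers, not all zero, and
\[
\xi(\bw_0)=b^k\Bigl(\frac aq-b^j\,\bh\cdot\bgam\Bigr),\qquad
\xi(\bw_l)=\frac{h_l}Q.
\]
By \eqref{Good}, we have $\max_{0\le l\le d}|\xi(\bw_l)|>d+1$. Select $\rho$ of
the $\bw_l$ whose determinant has the largest absolute value, say $\Delta$. By
Cramer's rule, every $\bw_l$ is a combination of these, modulo $U$, with
coefficients in $[-1,1]$. Minkowski's linear forms theorem thus provides a
non-zero $\xi$ with $\max_l|\xi(\bw_l)|\le\rho\Delta^{1/\rho}$. Hence
$\Delta\ge1$.

Together, the three selections give $r$ vectors in $\bR^r$ whose determinant has
absolute value at least $1$. Expand this determinant multilinearly in the
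$\dim U$ columns of the form $\pi\be_{i+1}-b\pi\be_i$. The absolute values of the
coefficients sum to $(b+1)^{\dim U}$, so one of the resulting determinants has
absolute value at least $(b+1)^{-\dim U}$. Its columns are distinct vectors of
the form $\pi\be_i$ or $Q^{-1}\pi\be'_l$, and at least $\dim U$ of them come from
the block. This proves \eqref{Minor}.

We may now apply Theorem \ref{Cover} to our $10b$ boxes, each dilated by
$e/(10b)$. The blocks are disjoint, so the sum of the dilated boxes has side at
most
\[
\frac e{10b}(10b+b)<3
\]
in each direction $\be_i$, and side $e/Q$ in each direction $\be'_l$. Translate
this sum so that its centre is $((1/2,\ldots,1/2),\bzero)$. It then meets every
coset of $\Lambda$, and its points with $\bx\in\bZ^n$ have $\bx\in\{0,1\}^n$ and
$|\by|_\infty\le2/Q$.

Given a residue $a_0$ modulo $q$, use the coset defined by
\[
\bx\in\bZ^n,\qquad b^n+[\bx]\equiv a_0\pmod q,\qquad
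\by\equiv(b^n+[\bx])\bgam-\bbet\pmod{\bZ^d}.
\]
Then $x=b^n+[\bx]$ has the required properties.
\end{proof}

Unless we say otherwise, we apply Lemma \ref{Blocks} by choosing $k$, putting
$n=10b(k+1)$, and dividing $\{0,\ldots,n-1\}$ into $10b$ blocks of equal length.

\subsection{Proof of Theorem \ref{AP}}

First suppose that $q$ is coprime to $b$. Let $k$ be least such that $b^k>q$.
Then \eqref{Good} holds with $d=0$, and $b^n\le(b^2q)^{10b}$. Lemma \ref{Blocks}
gives the result.

In general, write $q=q_0q_1$, where $q_1$ is coprime to $b$ and $q_0\mid b^i$ for
some $i\le\log_2q_0$. Take a multiple $x\in\cD$ of $q_1$ with
$x<2(b^2q_1)^{10b}$. Then $b^ix\in\cD$ is a multiple of $q$, and
$b^i\le q_0^{10b}$.

\subsection{Proof of Theorem \ref{Main}}

Let $Q\in\bN$, and let $k$ be least such that $b^k\ge(2b^2Q)^{10b}$. Then
$b^n\ll Q^{100b^2}$. It suffices to find $x\in\cD$ with
\[
x<2b^n,\qquad\|x\gamma\|\le2/Q,
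\]
for we may then take $Q\asymp N^{1/(100b^2)}$ when $N$ is large.

If every block satisfies \eqref{Good}, with $d=q=1$, then Lemma \ref{Blocks}
applies. Otherwise, since $2b^{-k}<1$, there exist integers $j\ge0$ and $h$ such
that
\[
j+k<n,\qquad1\le h\le2Q,\qquad\|b^jh\gamma\|\le2b^{-k}.
\]
By Theorem \ref{AP}, there is a multiple $x'\in\cD$ of $h$ with
\[
\frac{x'}h<2b^{20b}h^{10b-1}\le\frac{b^k}Q.
\]
Then $x=b^jx'$ lies in $\cD$, and
\[
x<2b^{j+k}<2b^n,\qquad\|x\gamma\|\le\frac{x'}h\|b^jh\gamma\|\le\frac2Q.
\]

\subsection{Proof of Theorem \ref{Sim}}

We prove by induction on $d\ge0$ that there exists $C_d=C_d(b)\ge1$ with the
following property. If $Q\ge2$ and $q\le Q$ are positive integers, and
$\bgam\in\bR^d$, then there exists $x\in\cD$ such that
\[
q\mid x,\qquad x\le Q^{C_d},\qquad\|x\bgam\|\le1/Q.
\]
The theorem follows upon taking $q=1$. The case $d=0$ is contained in Theorem
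\ref{AP}.

Let $d\ge1$. Writing $q=q_0q_1$ as before and replacing $(q,\bgam)$ by
$(q_1,b^i\bgam)$, we may assume that $q$ is coprime to $b$. Put
\[
Q_1=2(d+1)Q,\qquad Q_2=2dQQ_1,
\]
and let $k$ be least such that $b^k\ge2(d+1)QQ_2^{C_{d-1}}$. Then $b^n$ is
bounded by a fixed power of $Q$. If Lemma \ref{Blocks} applies with $2Q$ in place
of $Q$, then we are done. Otherwise, there exist $j<n$ and $(a,\bh)\ne\bzero$
such that
\[
|\bh|_\infty\le Q_1,\qquad
\Bigl|\frac aq-b^j\,\bh\cdot\bgam\Bigr|\le\frac{d+1}{b^k}<\frac1q.
\]
Necessarily $\bh\ne\bzero$, and we may assume that $h_d>0$.

Put $\bgam'=b^j(\gamma_1,\ldots,\gamma_{d-1})/h_d$. As $qh_d\le Q_2$, the
inductive hypothesis gives $x'\in\cD$ with
\[
qh_d\mid x',\qquad x'\le Q_2^{C_{d-1}},\qquad\|x'\bgam'\|\le1/Q_2.
\]
Let $x=b^jx'$, which is bounded by a fixed power of $Q$. For $l<d$, we have
$\|x\gamma_l\|\le Q_1/Q_2\le1/Q$. Furthermore,
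\[
x\gamma_d=\frac{x'a}{qh_d}-\sum_{l<d}h_lx'\gamma'_l
-\frac{x'}{h_d}\Bigl(\frac aq-b^j\,\bh\cdot\bgam\Bigr).
\]
The first term on the right is an integer, so
\[
\|x\gamma_d\|\le\frac{dQ_1}{Q_2}+\frac{(d+1)x'}{b^k}\le\frac1Q.
\]

\subsection{Proof of Theorem \ref{Inh}}

There exists $\tau\ge1$ such that $\|h\gamma\|\gg_\gamma h^{-\tau}$ for all
$h\in\bN$. Let $Q\ge2$ be an integer. For any $j\ge0$, the block
$\{j,\ldots,j+k\}$ satisfies \eqref{Good}, with $d=q=1$, for some
$k\ll_\gamma j+\log Q$. Choosing $10b$ such blocks in succession, we may apply
Lemma \ref{Blocks} with $n\ll_\gamma\log Q$. This gives $x\in\cD$ with
$x\le Q^{O_\gamma(1)}$ and $\|x\gamma-\beta\|\le2/Q$, as required.

\subsection{Proof of Theorem \ref{Pow}}

Let $\cC_K=\{0\}\cup(\cD\cap[1,b^K))$, which has $2^K$ elements. We use Green's
Weyl-type estimate, in the case of the digits $0$ and $1$.

\begin{thm}[Green {\cite[Proposition 2.1]{Green}}]\label{Weyl}
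Let $\ell\ge2$. There exists $B=B(b,\ell)$ with the following property. Let
$\theta\in\bR$, $0<\del<1$ and $K\in\bN$, and suppose that
\[
b^{\ell K}\ge(2/\del)^B,\qquad
\Bigl|\sum_{x\in\cC_K}\exp(2\pi i\theta x^\ell)\Bigr|\ge\del\,2^K.
\]
Then $\|q\theta\|\le(2/\del)^Bb^{-\ell K}$ for some positive integer
$q\le(2/\del)^B$.
\end{thm}

Let $Q$ be large, and put $K=\lceil C\log Q\rceil$, where $C=C(b,\ell)$ is a
large constant. It suffices to find $x\in\cD$ with $x\le Q^{O_\ell(1)}$ and
$\|x^\ell\gamma\|\le1/Q$.

Suppose that no non-zero $x\in\cC_K$ satisfies the latter inequality. The points
$x^\ell\gamma$, for $x\in\cC_K$, then have discrepancy $\gg1/Q$ modulo $1$. By
the Erd\H os--Tur\'an inequality, there is a positive integer $h\ll Q$ such that
Theorem \ref{Weyl} applies with $\theta=h\gamma$ and $\del=Q^{-2}$. We obtain
$q\le(2Q^2)^B$ with
\[
\|qh\gamma\|\le(2Q^2)^Bb^{-\ell K}.
\]
By Theorem \ref{AP}, there is a multiple $x\in\cD$ of $qh$ with $x\le Q^{C'}$,
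where $C'$ depends on $b$ and $\ell$ but not on $C$. As $C$ is large,
\[
\|x^\ell\gamma\|\le x^\ell\|qh\gamma\|\le Q^{\ell C'}(2Q^2)^Bb^{-\ell K}\le1/Q.
\]
This proves Theorem \ref{Pow}.

\begin{thebibliography}{99}

\bibitem{ALM} N. Alon, N. Linial and R. Meshulam, \emph{Additive bases of vector
spaces over prime fields}, J. Combin. Theory Ser. A \textbf{57} (1991), 203--210.

\bibitem{BFM} V. Bergelson, H. Furstenberg and R. McCutcheon, \emph{IP-sets and
polynomial recurrence}, Ergodic Theory Dynam. Systems \textbf{16} (1996),
963--974.

\bibitem{BFLMR} A. Burgin, A. Fragkos, M. T. Lacey, D. Mena and M. C. Reguera,
\emph{Integer Cantor sets: arithmetic combinatorial properties},
arXiv:2602.15292.

\bibitem{CDG} F. R. K. Chung, P. Diaconis and R. L. Graham, \emph{Random walks
arising in random number generation}, Ann. Probab. \textbf{15} (1987),
1148--1165.

\bibitem{Dem} J.-P. Demailly, \emph{Complex analytic and differential geometry},
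Institut Fourier, Grenoble, 2012.

\bibitem{DK} J.-P. Demailly and J. Koll\'ar, \emph{Semi-continuity of complex
singularity exponents and K\"ahler--Einstein metrics on Fano orbifolds}, Ann.
Sci. \'Ecole Norm. Sup. (4) \textbf{34} (2001), 525--556.

\bibitem{EMS} P. Erd\H os, C. Mauduit and A. S\'ark\"ozy, \emph{On arithmetic
properties of integers with missing digits I: distribution in residue classes},
J. Number Theory \textbf{70} (1998), 99--120.

\bibitem{Green} B. Green, \emph{Waring's problem with restricted digits},
Compos. Math. \textbf{161} (2025); arXiv:2309.09383.

\bibitem{Hei} H. Heilbronn, \emph{On the distribution of the sequence
$n^2\theta$ (mod $1$)}, Quart. J. Math. Oxford Ser. \textbf{19} (1948),
249--256.

\bibitem{Iyer} S. Iyer, \emph{Rational approximation with digit-restricted
denominators}, arXiv:2312.01076.

\bibitem{JLPT} F. Jaeger, N. Linial, C. Payan and M. Tarsi, \emph{Group
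connectivity of graphs---a nonhomogeneous analogue of nowhere-zero flow
properties}, J. Combin. Theory Ser. B \textbf{56} (1992), 165--182.

\bibitem{JoM} M. Jonsson and M. Musta\c t\u a, \emph{Valuations and asymptotic
invariants for sequences of ideals}, Ann. Inst. Fourier (Grenoble) \textbf{62}
(2012), 2145--2209.

\bibitem{JM} S.-Y. Jow and E. Miller, \emph{Multiplier ideals of sums via
cellular resolutions}, Math. Res. Lett. \textbf{15} (2008), 359--373.

\bibitem{Kee} P. Keevash, \emph{A proof of the Additive Basis Conjecture},
arXiv:2612.28575.

\bibitem{Kem} G. R. Kempf, \emph{Instability in invariant theory}, Ann. of Math.
(2) \textbf{108} (1978), 299--316.

\bibitem{Kon} S. Konyagin, \emph{Arithmetic properties of integers with missing
digits: distribution in residue classes}, Period. Math. Hungar. \textbf{42}
(2001), 145--162.

\bibitem{Laz} R. Lazarsfeld, \emph{Positivity in algebraic geometry II},
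Springer, Berlin, 2004.

\bibitem{Mus} M. Musta\c t\u a, \emph{The multiplier ideals of a sum of ideals},
Trans. Amer. Math. Soc. \textbf{354} (2002), 205--217.

\bibitem{OAI} OpenAI, \emph{Fujita's freeness conjecture}, preprint (2026),
\url{https://github.com/openai/math}.

\bibitem{Tak} S. Takagi, \emph{Formulas for multiplier ideals on singular
varieties}, Amer. J. Math. \textbf{128} (2006), 1345--1362.

\bibitem{WX} J. Wang and F. Xue, \emph{The flatness and subspace flatness
conjectures}, arXiv:2612.28987.

\bibitem{XZ} C. Xu and Z. Zhuang, \emph{Uniqueness of the minimizer of the
normalized volume function}, Camb. J. Math. \textbf{9} (2021), 149--176.

\end{thebibliography}

\end{document}
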